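\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ps}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{The entropy of rigid curves on Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a very general Calabi-Yau complete intersection threefold of degree $n$ in a projective space, for instance a quintic.
Katz, Klemm and Vafa predicted that the curves of degree $d$ on $X$, a curve of genus $g$ having weight $\binom{2g+2}{g+1+m}$,
account for the Bekenstein-Hawking entropy $\pi\sqrt{8d^3/(9n)-m^2}$ of a five-dimensional black hole.
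We prove that the smooth rigid curves of $X$ already supply this entropy: the logarithm of their weighted number is asymptotically
at least the predicted value, with the exact constant, for every spin allowed to the black hole.
This follows from an explicit lower bound for the number of rigid curves of degree $d$ and genus proportional to $d^{3/2}$.
The curves are obtained by smoothing weighted configurations of rational curves on a K3 surface.
We do not estimate the contribution of the remaining curves, which the Gopakumar-Vafa invariants count with signs.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective Calabi-Yau threefold of Picard number one and degree $n$, and let $\mathsf{GV}_{g,d}$ be its Gopakumar-Vafa invariants.
The Castelnuovo bound $g\leq \frac{d^2}{2n}+\frac d2+1$ predicts where these numbers can be nonzero.
Di Gennaro, Rapagnetta and Sabatino \cite{DRS} establish it in large degree for the five families of complete intersections,
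and Li, Liu, Perry and Zhao \cite{LLPZ} establish it in general up to an additive constant.
Here we ask how many curves there are below the bound. Set
$$
\Omega(d,m)=\sum_{g\geq 0}\binom{2g+2}{g+1+m}\mathsf{GV}_{g,d},\qquad G=G(d)=\sqrt{\frac{8d^3}{9n}}.
$$
Katz, Klemm and Vafa \cite{KKV} proposed the following answer (see also \cite[Section 2]{HKMT}).

\smallskip
{\bf Conjecture} (black hole entropy). {\it As $d\to\infty$, with $|m|/G$ small enough,}
\begin{equation}\label{BH}
\log\Omega(d,m)\sim \pi\sqrt{G^2-m^2}.
\end{equation}

\smallskip
The right-hand side is one quarter of the horizon area of the black hole of \cite{BMPV} with charge $d$ and spin $m/2$, which exists for $|m|<G$.
It comes from general relativity, not from a count of curves.
Counts reproducing such an area are known in physics for the product of a K3 surface and an elliptic curve \cite{SV,BMPV},
and for elliptic fibrations in large fibre degree \cite{V}. For the quintic this method leads outside the range of the Cardy formula \cite{HVX},
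and the evidence for (\ref{BH}) is numerical \cite{HKMT,AKP}.

\smallskip
By a {\it rigid curve} we mean a smooth connected curve $C\subset X$ with $H^0(C,N_{C/X})=0$.
Let $\mathsf R_{g,d}$ be the number of rigid curves of genus $g$ and degree $d$.
Each of them contributes $1$ to $\mathsf{GV}_{g,d}$, and nothing to the other invariants of degree $d$ \cite{P}.
Their total contribution to $\Omega(d,m)$ is therefore
$$
\Omega^{\rm rig}(d,m)=\sum_{g\geq 0}\binom{2g+2}{g+1+m}\mathsf R_{g,d}.
$$
Our main result says that this contribution reaches the full entropy.

\begin{theorem}\label{entropy}
Let $X\subset\Ps^r$ be a very general Calabi-Yau complete intersection threefold, of degree $n$.
Let $d\to\infty$, and let $m=m(d)$ be integers such that $m/G$ converges to a point of $(-1,1)$. Then
$$
\log\Omega^{\rm rig}(d,m)\geq (1-o(1))\,\pi\sqrt{G^2-m^2}.
$$
\end{theorem}

We deduce this from an estimate in each genus. Define a function $\sigma$ on $(0,\infty)$ by
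$$
\sigma(x)=
\begin{cases}
\sqrt{\lambda(2\pi-\lambda)}&\text{if } x=4\sin^2(\lambda/2),\ 0<\lambda\leq\pi,\\
\sqrt{\pi^2+\lambda^2}&\text{if } x=4\cosh^2(\lambda/2),\ \lambda\geq 0,
\end{cases}
$$
and for $0<\theta<1$ set
$$
\eta(\theta)=\min_{x>0}\left(\sigma(x)-\theta\log x\right).
$$

\begin{theorem}\label{rigid}
Let $X$ be as in Theorem \ref{entropy}. Let $d\to\infty$, and let $g=g(d)$ be integers with $g/G\to\theta\in(0,1)$. Then
$$
\log \mathsf R_{g,d}\geq (\eta(\theta)-o(1))\,G.
$$
\end{theorem}

Theorem \ref{rigid} splits into a geometric and a combinatorial statement. Both concern {\it diagrams}.
These are nodal curves with rational components and weighted nodes, mapped to a K3 surface whose type depends on that of $X$.
A diagram has a degree, a genus, a multiplicity and a skeleton. The definitions are in Section 2, $(i)$ and $(iii)$.

\begin{theorem}\label{smoothing}
Consider a finite set of diagrams of degree $d$ and genus $g$ with a common skeleton.
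On a general $X$ of the corresponding type, $\mathsf R_{g,d}$ is at least the sum of their multiplicities.
\end{theorem}

\begin{theorem}\label{counting}
Fix the type of $X$ and $\epsilon>0$, and let $g/G\to\theta\in(0,1)$. For $d\gg0$ there is a finite set of diagrams of degree $d$ and genus $g$,
with a common skeleton, whose multiplicities add up to at least $\exp((\eta(\theta)-\epsilon)G)$.
\end{theorem}

\begin{remark}\label{remarks}
$(i)$ Theorem \ref{entropy} does not prove (\ref{BH}). We give no matching upper bound, and families of curves may contribute to $\Omega(d,m)$ with either sign.
In the language of \cite{KKV}, we bound from below the number of BPS states, of which $\Omega(d,m)$ is a signed count.

\smallskip
$(ii)$ We know of no earlier count that produces the right-hand side of (\ref{BH}) on a threefold of Picard number one, even for $m=0$.
In that case the value is $\frac{4\pi}{3\sqrt{2n}}d^{3/2}$, as in \cite[(3.2)]{HKMT}, and we reach it with curves of genus about $2G/\pi$.

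\smallskip
$(iii)$ The use of a K3 surface in a singular threefold to produce rigid curves goes back to Clemens \cite{Cl}.
For curves of low genus see Knutsen \cite{Kn}. Ran \cite{R} constructs rigid curves of any given genus and all large degrees
on the general threefolds of types $(5)$ and $(2,4)$.

\smallskip
$(iv)$ The proofs also cover the weighted complete intersections $X_6\subset\Ps(1^4,2)$, $X_8\subset\Ps(1^4,4)$, $X_{3,4}\subset\Ps(1^5,2)$ and
$X_{4,4}\subset\Ps(1^4,2^2)$. In Section 2, $(i)$, take $S$ of degree $4$ and $(a,b)=(4,2)$, $(4,4)$, $(2,1)$, $(2,2)$ respectively.
\end{remark}

Let us describe the argument. We let $X$ break into two Fano threefolds meeting along a K3 surface $S$, and we look for curves which tend to $S$.
Such a curve is made of {\it floors}, which follow rational curves of $S$ at very different heights, and of {\it elevators},
which join two floors above a point where these rational curves cross. The terminology and the underlying picture come from the floor diagrams of
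Brugall\'e and Mikhalkin \cite{BM}. At almost every crossing we may put either no elevator, or one of any weight $w$, which can be smoothed in $w$ ways.
The main constraint is a bound on the net weight leaving each floor. The function $\sigma$ appears when one maximizes the number of choices under this constraint.
This way of counting was suggested by the product formula for abelian threefolds in \cite{BOPY}, and by the limit curves of \cite{CK}.
The treatment of a weighted node is modelled on relative stable maps \cite{Li}.
The floors are obtained by deforming trees of rational curves, a method due to \cite{Ch,BHT,LL}.

\smallskip
Counting all rigid curves with weight one, we get the following.

\begin{corollary}\label{total}
A threefold $X$ as in Theorem \ref{entropy} contains at least $\exp((\frac{\pi\sqrt5}{3}-o(1))G)$ rigid curves of degree $d$.
For the quintic this is $\exp((\frac{2\sqrt2\,\pi}{9}-o(1))d^{3/2})$.
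\end{corollary}

\section{Notation and preliminary results}

$(i)$ {\it The threefolds.} Let $S\subset\Ps=\Ps^{c+2}$ be a smooth K3 surface, complete intersection of forms $F=(F_1,\dots,F_c)$ of degrees $n_1,\dots,n_c$.
Let $h$ be its hyperplane class and $\kappa=h^2$. The type of $S$ and two integers $a,b$ are assigned to the type of $X$ as follows.
$$
\begin{array}{c|ccccc}
X&(5)&(2,4)&(3,3)&(2,2,3)&(2,2,2,2)\\ \hline
S&(4)&(4)&(2,3)&(2,3)&(2,2,2)\\
(a,b)&(4,1)&(1,1)&(2,1)&(1,1)&(1,1)
\end{array}
$$
In all cases $a,b\leq n_j$ for every $j$, and $n=\kappa(a+b)/(ab)$.
The general $X$ is the general complete intersection of type $(n_1,\dots,n_c,a+b)$ in $\Ps(1^{c+3},a,b)$.
Indeed, when $a>1$ the first equation eliminates the variable of weight $a$.

Let $u,v$ be the variables of weights $a,b$. Choose forms $f$, $\Phi_j$, $\Psi_j$ on $\Ps$ of degrees $a+b$, $n_j-a$, $n_j-b$.
We shall work on the threefolds
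\begin{equation}\label{Xdelta}
X_\delta:\qquad F=u\Phi+v\Psi,\qquad uv=\delta f,
\end{equation}
inside the total space of $\Oc_\Ps(a)\oplus\Oc_\Ps(b)$, which is an open subset of the weighted projective space.
The first group of equations defines a fourfold which is smooth along $S=\{u=v=0\}$, and $u,v$ are part of a system of local coordinates there.
If $f$ cuts a smooth curve on $S$, the same holds for $u,v,f$ at the points of this curve.
Then $X_\delta$ is smooth in a fixed neighbourhood of $S$, for every $\delta\neq0$.

\medskip
$(ii)$ {\it Unramified maps.} Let $\varphi:C\to S$ be an unramified morphism from a connected nodal curve.
The first order deformations of the pair $(C,\varphi)$, as a map to $\Ps$, are the sections of the normal bundle $N_\varphi$.
By adjunction there is an exact sequence of vector bundles
\begin{equation}\label{normal}
0\to\omega_C\to N_\varphi\to\varphi^*N_{S/\Ps}\to0 .
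\end{equation}
The image of a section in $\varphi^*N_{S/\Ps}=\bigoplus\varphi^*\Oc(n_j)$ is the first order variation of $F(\varphi)$.
A section which vanishes at a node does not smooth it.
A deformation which does not smooth a node induces a deformation of the curve normalized at that node.

\medskip
$(iii)$ {\it Diagrams.} Suppose that $S$ contains a line $\ell$. Let $\varphi_0:C_0\to S$ be an unramified morphism from a nodal curve
whose components $C_1,\dots,C_M$, $M\geq3$, are smooth and rational. We call them {\it floors}.
Being unramified, $\varphi_0$ maps $C_i$ birationally onto a curve $R_i$, whose degree we denote by $d_i$.
A node $e$ joins two floors, with indices $i(e)<j(e)$. We give it a positive integer {\it weight} $w(e)$, and we set
$$
\dv(i)=\sum_{i(e)=i}w(e)-\sum_{j(e)=i}w(e).
$$
For each $i<M$ we distinguish a node $e_i$ joining $C_i$ to $C_{i+1}$. The other nodes are the {\it elevators}.
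These data form a {\it diagram} if the following conditions hold.

\smallskip
(D1) $R_1=R_M=\ell$, and no curve other than $\ell$ occurs twice among the $R_i$.

\smallskip
(D2) $w(e_1)=w(e_{M-1})=1$. If $e$ is an elevator and $i(e)\leq i<j(e)$, then $w(e_i)/w(e)$ is an integer $\geq2$.

\smallskip
(D3) If $i(e)<i<j(e)$, then $\varphi_0(e)\notin R_i$. Two nodes joining the same floors have different images.

\smallskip
(D4) For $1<i<M$ we have $-b\,d_i<\dv(i)<a\,d_i$, and $\dv(i)=0$ if $R_i=\ell$.

\smallskip
The {\it degree} of the diagram is $\sum d_i$. Its {\it genus} is $p_a(C_0)$, which is the number of elevators.
Its {\it multiplicity} is the product of the weights of the elevators.
Its {\it skeleton} is the weighted chain obtained by normalizing $C_0$ at the elevators, together with its map to $S$.

\medskip
$(iv)$ {\it Rational curves on $S$.} We need many floors which are almost in general position.

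\begin{proposition}\label{floors}
Fix the type of $S$. There is a constant $c_0$ with the following property. For every $k\gg0$ there are a surface $S$ of this type, a line $\ell\subset S$,
and, for $k\leq k'<2k$, a set $\mathcal R_{k'}\subset|k'h|$ of at least $k^2/5$ integral rational curves with unramified normalization, such that:

\smallskip
(1) each of these curves meets $\ell$ in at least two points, and all its branches there are transverse to $\ell$;

\smallskip
(2) if $R\neq R'$ belong to a set of $N$ of these curves, then at least $\kappa k^2-c_0Nk$ points of $R\cap R'$ are ordinary nodes of the union of the $N$ curves.
\end{proposition}

\begin{proof}
$\bullet$ {\it A special surface.}
The hyperplane $x_0=0$ of $\Ps$ contains a complete intersection $\bar F=0$ of type $(n_1,\dots,n_c)$
which is the union of two smooth rational curves $A_+$ and $A_-$, meeting transversally at $\kappa/2+2$ points $o_1,o_2,\dots$.
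For $\kappa=4$ take two conics. For $\kappa=6$ take curves of types $(1,2)$ and $(2,1)$ on a quadric.
For $\kappa=8$ take general curves of classes $(2;1,1,0,0,0)$ and $(4;1,1,2,2,2)$ on a quartic Del Pezzo surface.

Let $\ell$ join $(1:0:\dots:0)$ to a point of $A_+\setminus A_-$. Define $S_0$ by $\bar F_j+x_0F_j'=0$, where the $F'_j$ are general forms vanishing on $\ell$.
By Bertini's theorem $S_0$ is smooth away from $\ell$ and $x_0=0$. It is smooth at the smooth points of $A_+\cup A_-$, and also at the $o_j$,
where the values of the $F'_j$ are general. At a point of $\ell$ with $x_0\neq0$, the differentials of the equations in the directions normal to $\ell$
form an arbitrary $c\times(c+1)$ matrix. Its rank drops in codimension two, so $S_0$ is smooth along $\ell$ too.

The intersection matrix of $A_+,A_-,\ell$ has determinant $2(\kappa/2+2)^2-6\neq0$, and $h=A_++A_-$.
By the local Torelli theorem, $S_0$ has arbitrarily small deformations $S$ on which $h$ and $\ell$ remain algebraic, while $A_+$ does not.
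Such an $S$ is a complete intersection of the same type, and it contains a line, which we still call $\ell$.

\smallskip
$\bullet$ {\it The curves.}
Take a chain of $2k'-4$ components, which are alternately copies of $A_+$ and $A_-$, starting with $A_+$, with nodes alternately over $o_1$ and $o_2$.
Attach four more components, at points over $o_3$. Two are copies of $A_+$, attached to the second component and to one further copy of $A_-$ in the first half of the chain.
Two are copies of $A_-$, attached to the penultimate component and to one further copy of $A_+$ in the second half.
We get at least $((k'-5)/2)^2\geq k^2/5$ non-isomorphic unramified stable maps of genus zero and class $k'h$.
To the left of any node of the chain there are more copies of $A_+$ than of $A_-$.
Hence every node cuts off a subtree whose class is $jh+j'A_+$ with $j'\neq0$.

Over the $20$-dimensional Kuranishi space of $S_0$, the space of stable maps has dimension at least $20+\chi(\omega)=19$ at such a map.
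It is unramified over the base, because $H^0(\omega)=0$, and it maps into the smooth hypersurface along which $h$ remains algebraic.
So the map deforms over this whole hypersurface, and in particular to $S$. All its nodes are smoothed there, since $A_+$ is not algebraic on $S$.
For $S$ close to $S_0$ we obtain non-isomorphic unramified maps $\Ps^1\to S$. Their images are distinct, and they form $\mathcal R_{k'}$.

\smallskip
$\bullet$ {\it The intersections.}
A {\it crossing} is an unordered pair of distinct points, on the normalizations of these curves, having the same image.
Let $R\in\mathcal R_{k'}$. For each of the $\kappa/2$ points $o_j$ with $j\geq3$, and each sign,
the tree has at least $k'-4$ copies of $A_\pm$ without a node over $o_j$.
Thus we can fix $k'-4$ discs in the normalization of $R$ which are close to a given disc around $o_j$ in $A_\pm$.
Two discs near the same $o_j$ and of opposite signs meet once, transversally. We call these crossings {\it principal}, and all the others {\it secondary}.

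Two curves $R\in\mathcal R_{k'}$ and $R'\in\mathcal R_{k''}$ have at most $\kappa k'k''$ crossings with each other, and $\kappa(k'-4)(k''-4)$ are principal.
The curve $R$ has at most $p_a(R)=\kappa k'^2/2+1$ crossings with itself, and $\kappa(k'-4)^2/2$ are principal.
In both cases there are $O(k)$ secondary crossings.

The $k'$ copies of $A_+$ give $k'=R\cdot\ell$ branches of $R$ transverse to $\ell$.
They do not all meet $\ell$ at one point, since this would produce $\binom{k'}2$ secondary crossings. This proves (1).

For (2), let $o$ be the image of a principal crossing of $R$ with $R'$, and suppose that $o$ is not an ordinary node of the union.
Let $N_o$ be the number of secondary crossings of the union over $o$ which involve $R$ or $R'$.
There is a third branch through $o$, and it cannot form a principal crossing with both of the given ones. So $N_o\geq1$.
Let $p_\pm$ and $q_\pm$ be the numbers of discs of $R$ and of $R'$ of each sign through $o$.
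From the inequality $pq\leq1+2\binom p2+2\binom q2$, the number of principal crossings of $R$ with $R'$ over $o$ is
$$
p_+q_-+p_-q_+\leq 2+2N_o\leq4N_o .
$$
Since $\sum_oN_o=O(Nk)$, assertion (2) follows.
\end{proof}

\medskip
$(v)$ {\it The function $\sigma$.} For $x,y>0$ set
$$
Z_x(y)=1+x\sum_{w\geq1}we^{-wy}.
$$

\begin{lemma}\label{sigma}
We have
\begin{equation}\label{integral}
\int_0^\infty\log Z_x(y)\,dy=\frac{\sigma(x)^2}{2}.
\end{equation}
The function $x\sigma'(x)$ is an increasing bijection from $(0,\infty)$ to $(0,1)$. The function $\eta$ is continuous, and
$\eta(x\sigma'(x))=\sigma(x)-x\sigma'(x)\log x$.
\end{lemma}

\begin{proof}
For $x=4\sin^2(\lambda/2)$ we have $Z_x(y)=(1-e^{i\lambda-y})(1-e^{-i\lambda-y})/(1-e^{-y})^2$. So the integral is
$$
\sum_{j\geq1}\frac{2-2\cos j\lambda}{j^2}=\frac{\pi^2-(\pi-\lambda)^2}{2}.
$$
Since $x=2+2\cos(\pi-\lambda)$, analytic continuation in $(\pi-\lambda)^2$ gives (\ref{integral}) for $x>4$ as well. It follows that
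$$
\sigma(x)=\min_{t>0}\left(\frac t2+\int_0^\infty\log Z_x(ty)\,dy\right).
$$
The expression in brackets is jointly convex in $(\log x,t)$. Hence the analytic function $\sigma$ is convex in $\log x$.
Its derivative $x\sigma'(x)$ equals $(\pi-\lambda)\tan(\lambda/2)/\sigma(x)$ for $x<4$, and $\lambda\coth(\lambda/2)/\sigma(x)$ for $x>4$.
So it increases from $0$ to $1$, and the minimum defining $\eta(\theta)$ is attained where $x\sigma'(x)=\theta$.
Finally $\eta$ is concave, hence continuous.
\end{proof}

\section{The proof of Theorem \ref{smoothing}}

\begin{proof}[Proof of Theorem \ref{smoothing}]
Until the last step we consider one diagram $\varphi_0:C_0\to S$. The conditions imposed on $f,\Phi,\Psi$ in Step 1 hold for a general choice,
so the same threefolds (\ref{Xdelta}) serve for all the diagrams.

\medskip
$\bullet$ {\it Step 1. The choice of $f$, $\Phi$ and $\Psi$.}

\smallskip
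A general $f$ cuts on $S$ a smooth curve, which meets $\varphi_0(C_0)$ transversally at smooth points.
Let $\Gamma\subset C_0$ be the set of its zeros. It has $(a+b)d_i$ points on $C_i$, and contains no node.
By (D2) and (D4) we can choose a subset $D\subset\Gamma$ with $ad_i-\dv(i)$ points on $C_i$.
On the floors over $\ell$ this number is $a-1$ for $i=1$, is $a$ for $1<i<M$, and is $a+1$ for $i=M$.
We choose the corresponding subsets of $\ell$ so that each is contained in the next.

Let $u_i$ be the rational section of $\varphi_0^*\Oc(a)|_{C_i}$, unique up to a scalar, with divisor
$$
(D\cap C_i)+\sum_{i(e)=i}w(e)\,e-\sum_{j(e)=i}w(e)\,e .
$$
By (D2) no elevator lies on $C_1$ or $C_M$. So $u_1$ and $v_M=f/u_M$ are regular sections of $\Oc_\ell(a)$ and $\Oc_\ell(b)$, vanishing at $e_1$ and $e_{M-1}$ respectively.
We claim that for general $f,\Phi,\Psi$, and every choice of $D$:

\smallskip
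(A) if $p\neq q$ are points of $C_i$ with the same image, and are not nodes of $C_0$, then $u_i(p)\neq u_i(q)$;

\smallskip
(B) the sections $u_1\Phi$ and $v_M\Psi$ of $N_{S/\Ps}|_\ell$ do not lift to $N_{\ell/\Ps}$.

\smallskip
In (A) the curve $R_i$ is singular, so $1<i<M$. By (D4), $D\cap C_i$ is a nonempty proper subset of $\Gamma\cap C_i$.
If we replace one of its points by a point of the complement, then $u_i(p)/u_i(q)$ is multiplied by a cross-ratio of four distinct points, which is not $1$.
As $f$ varies, the monodromy group of $\Gamma\cap C_i$ is the full symmetric group \cite[Chapter III, \S1]{ACGH}.
So the pairs $(f,D\cap C_i)$ form an irreducible finite cover of an open set of forms $f$, on which $u_i(p)/u_i(q)$ is not identically $1$. This gives (A).

For (B), note that $H^1(N_{\ell/\Ps}(-e_1))=0$. So both maps in
$$
H^0(N_{S/\Ps}|_\ell(-e_1))\to H^1(N_{\ell/S}(-e_1))\to H^1(N_{\ell/S})\cong\mathbb C
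$$
are surjective. Since $a\leq n_j$, the first space is spanned by the products $u\Phi$ with $u\in H^0(\Oc_\ell(a)(-e_1))$.
Hence a general product does not lift. For general $f$ the section $u_1$ is general. The same argument applies to $v_M\Psi$.

\medskip
$\bullet$ {\it Step 2. A family of curves with a line bundle.}

\smallskip
The curve $C_0$, marked by $\Gamma$, is stable. Its Kuranishi family has a smooth base $\Delta$ of dimension $3g-3+|\Gamma|$,
and can be described by plumbing \cite[Chapter XI]{ACG}. Thus $\Delta$ has one coordinate $t_e$ for each node, and further coordinates which move the special points of the floors.
The family is covered by open sets $O_i$, one for each floor, and $O_e=\{\xi_e\zeta_e=t_e\}$, one for each node.
The only overlaps are $O_e\cap O_{i(e)}$, where $\xi_e$ is invertible, and $O_e\cap O_{j(e)}$, where $\zeta_e$ is invertible.

Define a manifold $B\to\Delta$ as follows. We keep the further coordinates. We replace the $t_e$ by coordinates $\tau_1,\dots,\tau_{M-1}$
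and by one coordinate $y_e\in\mathbb C^*$ for each elevator. We add two coordinates $\alpha,\beta$. With the convention $y_{e_i}=1$, the map to $\Delta$ is
\begin{equation}\label{te}
t_e=y_e\prod_{i(e)\leq i<j(e)}\tau_i^{\,w(e_i)/w(e)} .
\end{equation}
In particular $t_{e_i}=\tau_i$, and $\dim B=\dim\Delta+2$. Let $\mathcal C\to B$ be the induced family. Setting $z_i=\prod_{j<i}\tau_j^{w(e_j)}$, we have
\begin{equation}\label{heights}
z_{i(e)}\,t_e^{w(e)}=y_e^{w(e)}z_{j(e)} .
\end{equation}
Let $\mathcal L$ be the line bundle on $\mathcal C$ with generators $1_i$ on $O_i$ and $1_e$ on $O_e$, glued by
$$
1_{i(e)}=\xi_e^{w(e)}\,1_e,\qquad 1_{j(e)}=(y_e/\zeta_e)^{w(e)}\,1_e .
$$
By (\ref{heights}), the following formulas define regular sections $s$ of $\mathcal L$ and $s'$ of $\mathcal L^{-1}$, with $ss'=z_M$:
\begin{equation}\label{sections}
\begin{array}{lll}
s=z_i\,1_i,&s'=(z_M/z_i)\,1_i^{-1}&\text{on }O_i,\\[3pt]
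s=z_{i(e)}\xi_e^{w(e)}\,1_e,\quad&s'=(z_M/z_{j(e)})(\zeta_e/y_e)^{w(e)}\,1_e^{-1}\quad&\text{on }O_e.
\end{array}
\end{equation}

When all the coordinates except the $y_e$ vanish, the fibre is $C_0$, and $\mathcal L$ has degree $\dv(i)$ on $C_i$.
The floors are rational and the nodes $e_i$ form a spanning tree of the dual graph.
Therefore the numbers $y_e^{w(e)}$, for $e$ an elevator, identify $(\mathbb C^*)^g$ with the component of $\operatorname{Pic}(C_0)$ of this multidegree.
It follows that {\it the number of points $y^0=(y^0_e)$ at which $\mathcal L|_{C_0}\cong\varphi_0^*\Oc(a)(-D)$ is the multiplicity of the diagram}.

Fix such a point, and shrink $B$ around it. Let $U_0$ be a section of $\varphi_0^*\Oc(a)\otimes\mathcal L^{-1}$ with divisor $D$, and let $V_0=f(\varphi_0)/U_0$.
We normalize $u_i$ by $u_i=U_0\,1_i$. By (\ref{sections}), $sU_0$ equals $u_1$ on $C_1$ and vanishes on the other floors,
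while $s'V_0$ equals $v_M$ on $C_M$ and vanishes on the other floors.

\medskip
$\bullet$ {\it Step 3. The deformation space is a smooth surface.}

\smallskip
Consider the data of a point of $B$, a map $\varphi$ from the corresponding curve to $\Ps$,
and sections $U$ of $\varphi^*\Oc(a)\otimes\mathcal L^{-1}$ and $V$ of $\varphi^*\Oc(b)\otimes\mathcal L$, such that
\begin{equation}\label{system}
F(\varphi)=\alpha\,sU\,\Phi(\varphi)+\beta\,s'V\,\Psi(\varphi),\qquad UV=f(\varphi),
\end{equation}
and such that $f(\varphi)$ vanishes at the marked points. Let $\mathcal M$ be the germ at $(\varphi_0,U_0,V_0)$ of the analytic space of these data.

The solutions of (\ref{system}) are the sections, over the fibres of $\mathcal C\to B$, of a morphism $\mathcal Y\to\mathcal C$.
Since $U_0$ and $V_0$ have no common zero, this morphism is smooth of relative dimension three along the given section.
There its relative tangent bundle is an extension of $\varphi_0^*T_S$ by $\Oc_{C_0}$, so it has Euler characteristic $3-3g$.
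The usual bound for spaces of sections (compare with \cite[I.2.15 and II.1.7]{Ko}) gives
\begin{equation}\label{dimension}
\dim\mathcal M\geq\dim B+(3-3g)-|\Gamma|=2 .
\end{equation}
The group $\mathbb C^*$ acts locally on $\mathcal M$, with weights $1,-1,-1,1$ on $U,V,\alpha,\beta$.
We claim that {\it a tangent vector at the origin of $\mathcal M$, which is killed by one of the forms $d\alpha$, $d\beta$, $d\tau_i$, is tangent to the orbit}.

We write $\dot\alpha,\dot\beta,\dot\tau_i,\dot y_e$ for the components of the vector. By (D2) and (\ref{te}) it smooths no elevator.
So it induces a first order deformation $\vartheta$ of the skeleton $T$, as a map to $\Ps$.
By (\ref{system}), the image of $\vartheta$ in $\varphi_0^*N_{S/\Ps}$ is $\dot\alpha\,u_1\Phi$ on $C_1$, is $\dot\beta\,v_M\Psi$ on $C_M$, and is zero on the other floors.

Suppose that $\dot\tau_i=0$, or that $\dot\beta=0$, in which case we put $i=M$.
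Then $\vartheta$ induces a deformation of $C_1\cup\dots\cup C_i$ whose image in $\varphi_0^*N_{S/\Ps}$ is supported on $C_1$.
If $i>1$, by (\ref{normal}) it restricts on $T'=C_2\cup\dots\cup C_i$ to a section of $\omega_{T'}(e_1)$.
This bundle has no sections, because $T'$ is connected of genus zero. So $e_1$ is not smoothed.
In all cases we obtain a deformation of $C_1$ alone, that is, a lift of $\dot\alpha\,u_1\Phi$ to $N_{\ell/\Ps}$. By (B) we get $\dot\alpha=0$.
Symmetrically, each of the conditions $\dot\tau_i=0$ and $\dot\alpha=0$ implies $\dot\beta=0$.

So under the hypothesis of the claim $\dot\alpha=\dot\beta=0$, and $\vartheta\in H^0(\omega_T)=0$.
The marked points do not move on $T$, as they are simple zeros of $f(\varphi_0)$.
Neither do the two points over an elevator, as the corresponding branches have distinct tangents.
Hence the deformation of the marked curve and of its map is trivial, and the vector has image zero in $\Delta$.
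Now $UV=f(\varphi_0)$ shows that the divisor of $U$ is constant. So the class of $\mathcal L$ is constant, $\dot y_e=0$ for all $e$,
and $U$ varies only by a scalar. This proves the claim.

By the claim and (\ref{dimension}), $\mathcal M$ is a smooth surface, and each of the functions $\alpha,\beta,\tau_i$ defines a smooth curve on it.
These curves contain the orbit of the origin, so they coincide. Therefore $\beta/\alpha$ and $\tau_i/\alpha$ are units on $\mathcal M$, and
$$
\delta=\alpha\beta z_M
$$
is a unit times a positive power of $\alpha$.

Choose a disc in $\mathcal M$ through the origin, parametrized by $\alpha$. For small $\alpha\neq0$ all the $t_e$ are nonzero.
So the corresponding curve $C^\alpha$ is smooth and connected, of genus $g$. Setting $u=\alpha sU$ and $v=\beta s'V$, we get from (\ref{system}) a map of degree $d$
$$
(\varphi,u,v):C^\alpha\to X_\delta .
$$
Its image tends to $S$, hence lies in the smooth locus of $X_\delta$.

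\medskip
$\bullet$ {\it Step 4. For small $\alpha\neq0$ this map is an embedding.}

\smallskip
It is unramified, because $\varphi_0$ is. Suppose that for a sequence $\alpha\to0$ it identifies two points $p_\alpha\neq q_\alpha$.
We may assume that they converge to points $p,q$ of $C_0$, with $\varphi_0(p)=\varphi_0(q)=o$.
Since $\varphi_0$ is unramified, $p\neq q$. Note that $z_j/z_i\to0$ for $i<j$.

\smallskip
First case: $f(o)\neq0$. Then $U$ is invertible near $p$ and $q$. If $p$ is a smooth point of $C_0$ lying on $C_i$, set $J(p)=\{i\}$. By (\ref{sections}),
$$
u(p_\alpha)/(\alpha z_i)\to u_i(p)\neq0 .
$$
If $p$ is a node $e$, let $J(p)$ be the open real interval $(i(e),j(e))$. Both $\xi_e$ and $\zeta_e$ tend to zero at $p_\alpha$, so by (\ref{heights}) and (\ref{sections}),
$$
u(p_\alpha)/(\alpha z_{i(e)})\to0,\qquad u(p_\alpha)/(\alpha z_{j(e)})\to\infty .
$$
Thus $u(p_\alpha)=u(q_\alpha)$ forces $J(p)\cap J(q)\neq\emptyset$. If $p$ and $q$ are both smooth, they lie on the same floor, and we contradict (A).
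If just one is a node, we contradict (D3). If both are nodes, either they join the same floors,
or an endpoint of one interval lies inside the other. Again we contradict (D3).

\smallskip
Second case: $f(o)=0$. Then $o$ is a smooth point of $\varphi_0(C_0)$. By (D1), $p$ and $q$ lie on two floors over $\ell$, say $p\in C_i$ and $q\in C_j$ with $i<j$.
If $p\notin D$, then $U_0(p)\neq0$, and $u(q_\alpha)/u(p_\alpha)\to0$.
If $p\in D$, then $q\in D$ by the choice made in Step 1. So $V_0(q)\neq0$, and $v(p_\alpha)/v(q_\alpha)\to0$. Both are impossible.

\medskip
$\bullet$ {\it Step 5. For small $\alpha\neq0$ the curve $C^\alpha$ is rigid in $X_\delta$.}

\smallskip
Take a first order deformation $(\varphi,u,v)$ of $C^\alpha$ inside $X_\delta$, and mark it by the zeros of $f(\varphi)$.
The marked curve is induced by a tangent vector to $\Delta$. Since no $\tau_i$ vanishes, (\ref{te}) determines the variation of the $\tau_i$ and the $y_e$.
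Keep $\alpha$ constant. As $s$ and $s'$ are invertible on $C^\alpha$, we may put
$$
\beta=\delta/(\alpha z_M),\qquad U=u/(\alpha s),\qquad V=v/(\beta s') .
$$
This is a tangent vector to $\mathcal M$ which is killed by $d\delta$ and induces the given deformation.
But $d\delta\neq0$ for small $\alpha\neq0$, so its kernel is tangent to the $\mathbb C^*$-orbit, along which $(\varphi,u,v)$ is constant.
Hence $H^0(N_{C^\alpha/X_\delta})=0$. The canonical bundle is trivial, so $\chi(N_{C^\alpha/X_\delta})=0$, and $H^1$ vanishes too.

\medskip
$\bullet$ {\it Step 6. Different choices give different curves.}

\smallskip
On our disc $\delta$ takes every small value. So each pair formed by a diagram and a point $y^0$ gives at least one rigid curve on $X_\delta$, for every small $\delta\neq0$.
Suppose that two pairs give the same curve for a sequence $\delta\to0$.
The projections of these curves to $\Ps$ have a unique limit as stable maps, so the two maps $\varphi_0$ are isomorphic.
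By (D1), an isomorphism is the identity on the floors which do not lie over $\ell$.
It is also the identity on the others, since each of them is attached to one of the former at a point prescribed by the skeleton.
So the two diagrams have the same elevators, and $\varphi_0$ has no nontrivial automorphism.

We may use the same Kuranishi family for both pairs. For small $\delta$ in the sequence, the two curves are then the same fibre of this family, with the same $\varphi$ and $u$.
By (\ref{sections}), $w(e)$ is the winding number of $u$ along a small circle $|\xi_e|=\text{const}$, in a trivialization of $\Oc(a)$ near $\varphi_0(e)$.
So the weights agree. By (\ref{te}) the $y_e$ agree, and so do their limits $y^0_e$. The two pairs are equal.

Thus, for small $\delta\neq0$, the smooth locus of $X_\delta$ contains the required number of smooth curves with $H^0(N)=H^1(N)=0$.
At each of them the relative Hilbert scheme is \'etale over the space of equations of type $(n_1,\dots,n_c,a+b)$.
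So they deform to distinct rigid curves on the general $X$.
\end{proof}

\section{The proof of Theorem \ref{counting}}

For a sequence $p=(p_w)_{w\geq1}$ of nonnegative numbers with $|p|=\sum p_w<1$, set
$$
H(p)=-(1-|p|)\log(1-|p|)-\sum_wp_w\log\frac{p_w}{w}.
$$
This function is nonnegative and concave, and $H(0)=0$.
A {\it profile} is a finite sequence $\rho=(\rho_1,\dots,\rho_W)$ of nonnegative smooth functions of $(t,y)$, with compact support in $(0,1)\times(0,\infty)$,
such that $|\rho|<1$ and
\begin{equation}\label{flow}
-b<E'(t)<a,\qquad\text{where}\quad E(t)=\int_0^\infty y\sum_ww\rho_w(t,y)\,dy .
\end{equation}
The function $\rho_w$ will prescribe the proportion of crossings occupied by elevators of weight $w$, at height $t$ and of length $y$. Set
$$
\gamma=\int_0^1\sqrt{2\min(at,b(1-t))}\,dt=\sqrt{\frac{8ab}{9(a+b)}}=\sqrt{\frac{8\kappa}{9n}} .
$$

\begin{lemma}\label{profile}
For $0<\theta<1$ and $\epsilon>0$ there is a profile with
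$$
\iint|\rho|=\gamma\theta,\qquad\iint H(\rho)>\gamma(\eta(\theta)-\epsilon).
$$
\end{lemma}

\begin{proof}
Choose $x$ so that $\theta'=x\sigma'(x)$ is slightly larger than $\theta$, and write $\sigma=\sigma(x)$. Let
$$
p_w(y)=\frac{xwe^{-wy}}{Z_x(y)} .
$$
Then $|p|=x\,\partial_x\log Z_x$ and $\sum wp_w=-\partial_y\log Z_x$. Moreover $H(p)=\log Z_x+y\sum wp_w-|p|\log x$.
Differentiating (\ref{integral}) in $x$, and integrating by parts in $y$, we get
$$
\int_0^\infty|p|\,dy=\sigma\theta',\qquad\int_0^\infty y\sum_wwp_w\,dy=\frac{\sigma^2}2,\qquad\int_0^\infty H(p)\,dy=\sigma\eta(\theta').
$$

Let $E_0\geq0$ be smooth, with compact support in $(0,1)$ and $-b<E_0'<a$.
Let $0\leq\chi\leq1$ be smooth, with compact support in $(0,\infty)$. For $\epsilon_0>0$ put
$$
\psi=\frac{\sqrt{2(E_0+\epsilon_0)}}{\sigma},\qquad
\rho_w(t,y)=\frac{E_0(t)}{E_0(t)+\epsilon_0}\,(\chi p_w)\!\left(\frac y{\psi(t)}\right)\quad(w\leq W).
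$$
The corresponding $E$ is $E_0$ times a constant between $0$ and $1$, so $\rho$ is a profile.
Let $\epsilon_0\to0$, $\chi\to1$, $W\to\infty$, and then let $E_0$ tend uniformly to $\min(at,b(1-t))$.
For $0\leq p'_w\leq p_w$, Gibbs' inequality gives
$$
0\leq H(p')\leq\log Z_x+y\sum wp_w+|p|\,|\log x| .
$$
So, after rescaling $y$ by $\psi(t)$, dominated convergence shows that $\iint|\rho|\to\gamma\theta'$ and $\iint H(\rho)\to\gamma\eta(\theta')$.
Finally we multiply $\rho$ by a constant $c'$ slightly smaller than $1$, so that the first integral becomes $\gamma\theta$.
The result is still a profile. We conclude because $H(c'\rho)\geq c'H(\rho)$ and $\eta$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counting}]
Fix a profile $\rho=(\rho_1,\dots,\rho_W)$ as in Lemma \ref{profile}, supported in $[t_0,1-t_0]\times(0,y_0]$ with $t_0>0$.
All the estimates below are for $d\to\infty$, and are uniform in the indices $i,j$. Set
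$$
k=\lfloor d^{2/5}\rfloor,\qquad\nu=\kappa k^2,\qquad\Lambda=\sqrt{d/\nu},
$$
and take $S$, $\ell$ and $\mathcal R_{k'}$ from Proposition \ref{floors}.

\medskip
$\bullet$ {\it Step 1. The skeleton.}

\smallskip
Write $d-2=j_0+\kappa(k'+kM')$ with $0\leq j_0<\kappa$ and $k\leq k'<2k$, and let $M=M'+j_0+3$.
Then $M\sim d/(\kappa k)$ has order $d^{3/5}$, and $\Lambda$ has order $d^{1/10}$. Moreover
\begin{equation}\label{scales}
\frac{\nu\Lambda^2}{M}\sim\kappa k,\qquad \nu M\Lambda\sim\frac{d^{3/2}}{\sqrt\kappa}=\frac G\gamma .
\end{equation}
Let $R_i=\ell$ for $i=1,3,\dots,2j_0+1$ and for $i=M$. Take $R_2\in\mathcal R_{k'}$, and the remaining $R_i$ in $\mathcal R_k$, all distinct.
This is possible because $M=o(k^2)$. The total degree is $d$, and (D1) holds.
By Proposition \ref{floors} we can successively glue the normalizations of $R_i$ and $R_{i+1}$ at a transverse crossing $e_i$, whose image differs from that of $e_{i-1}$.
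We give weight $1$ to $e_1$ and $e_{M-1}$, and weight $2\cdot W!$ to the other $e_i$.

\medskip
$\bullet$ {\it Step 2. The elevators.}

\smallskip
Consider the pairs $(i,j)$ with $t_0\leq i/M\leq1-t_0$ and $0<j-i\leq y_0\Lambda$.
For $d\gg0$, all the curves $R_l$ with $|l-i|\leq2y_0\Lambda$ belong to $\mathcal R_k$.
Call a point of $R_i\cap R_j$ {\it free} if it is an ordinary node of the union of these curves, and is not the image of $e_{i-1}$, $e_i$, $e_{j-1}$ or $e_j$.
Since $\Lambda=o(k)$, Proposition \ref{floors} shows that there are $(1-o(1))\nu$ free points.

By (\ref{scales}) and Lemma \ref{profile},
$$
\sum_{i,j,w}\nu\,\rho_w\!\left(\frac iM,\frac{j-i}\Lambda\right)\sim\nu M\Lambda\,\gamma\theta\sim g .
$$
Multiply all the terms by a common factor $c_d\to1$, so that their sum is exactly $g$.
Then round each term up or down to an integer $N_{ijw}$, keeping the sum equal to $g$.
For each pair $(i,j)$ choose disjoint sets of $N_{ij1},\dots,N_{ijW}$ free points. There is room for this because $\max|\rho|<1$.
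At the points of the $w$-th set, glue $C_i$ to $C_j$ by elevators of weight $w$.

By the definition of a free point, no point of a floor is used twice.
So every such choice gives an unramified map from a nodal curve of genus $g$, and (D3) holds. Condition (D2) holds by the choice of the weights $w(e_i)$.

\medskip
$\bullet$ {\it Step 3. Condition (D4).}

\smallskip
No elevator meets $C_2$ or a floor over $\ell$, and (D4) is clear for these floors. Any other floor has degree $\kappa k$.
The nodes $e_i$ and the rounding errors contribute $O(\Lambda)$ to $\dv(i)$. Extending $\rho$ by zero, and using Taylor's formula and (\ref{scales}), we get
\begin{align*}
\dv(i)&=c_d\,\nu\sum_{l\geq1}\sum_ww\left[\rho_w\!\left(\frac iM,\frac l\Lambda\right)-\rho_w\!\left(\frac{i-l}M,\frac l\Lambda\right)\right]+O(\Lambda)\\
&=\frac{\nu\Lambda^2}{M}\left(E'(i/M)+o(1)\right)+O(\Lambda)=\kappa k\left(E'(i/M)+o(1)\right).
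\end{align*}
Since $E'$ has compact support, (\ref{flow}) gives (D4) for $d\gg0$.

\medskip
$\bullet$ {\it Step 4. The count.}

\smallskip
The choices for different pairs $(i,j)$ are independent. For one pair, the number of choices is a multinomial coefficient,
and each choice contributes the factor $\prod_ww^{N_{ijw}}$ to the multiplicity. By Stirling's formula, the logarithm of the product of these two numbers is
$$
\nu\,H\!\left(\rho\left(\frac iM,\frac{j-i}\Lambda\right)\right)+o(\nu).
$$
There are $O(M\Lambda)$ pairs. So, by (\ref{scales}), the logarithm of the sum of all the multiplicities is
$$
\frac G\gamma\left(\iint H(\rho)+o(1)\right).
$$
By Lemma \ref{profile} this exceeds $(\eta(\theta)-\epsilon)G$ for $d\gg0$.
\end{proof}

\section{The proofs of Theorems \ref{rigid} and \ref{entropy}, and of Corollary \ref{total}}

\begin{proof}[Proof of Theorem \ref{rigid}]
For each pair $(g,d)$ the number $\mathsf R_{g,d}$ is constant on a dense Zariski open set of threefolds of the given type.
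A very general $X$ lies in all these open sets. Now combine Theorem \ref{smoothing} with Theorem \ref{counting}, and let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Let $\mu=\lim|m|/G$. Choose $\lambda\geq0$ with $\mu=\lambda/\sqrt{\pi^2+\lambda^2}$, and set
$$
x=4\cosh^2(\lambda/2),\qquad\theta=x\sigma'(x),\qquad g=\lfloor\theta G\rfloor .
$$
By Lemma \ref{sigma} and its proof, $0<\theta<1$ and $\mu=\theta\tanh(\lambda/2)$. So $|m|/g\to\tanh(\lambda/2)$, and Stirling's formula gives
$$
\log\binom{2g+2}{g+1+m}=(\theta\log x-\lambda\mu+o(1))\,G .
$$
By Theorem \ref{rigid} and Lemma \ref{sigma}, $\log\mathsf R_{g,d}\geq(\sigma(x)-\theta\log x-o(1))G$.
All the terms of $\Omega^{\rm rig}(d,m)$ are nonnegative, so we may keep only the one of genus $g$. We obtain
$$
\liminf_{d\to\infty}\frac{\log\Omega^{\rm rig}(d,m)}{G}\geq\sigma(x)-\lambda\mu=\frac{\pi^2}{\sqrt{\pi^2+\lambda^2}}=\pi\sqrt{1-\mu^2},
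$$
which is the assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{total}]
Apply Theorem \ref{rigid} with $\theta=\sigma'(1)$. Since $1=4\sin^2(\pi/6)$, Lemma \ref{sigma} gives $\eta(\theta)=\sigma(1)=\pi\sqrt5/3$.
For the quintic, $G=\frac{2\sqrt2}{3\sqrt5}d^{3/2}$.
\end{proof}

\end{document}
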